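\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\Cau}{\mathcal C}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Rakhmanov's theorem in the complex plane]{Rakhmanov's theorem for the Widom factors in the complex plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 42C05; Secondary 30C10, 30E20, 41A50}
\keywords{Widom factors, Rakhmanov's theorem, ratio asymptotics, extremal polynomials, Cauchy transform, isospectral torus}

\begin{abstract}
We prove Rakhmanov's theorem on every plane continuum with Ahlfors regular boundary, in particular on piecewise smooth Jordan curves and arcs. If a measure has almost everywhere positive density with respect to the equilibrium measure, then the ratios of consecutive extremal polynomials converge to a multiple of the exterior conformal map, and the Widom factors obey a relative Szeg\H{o} theorem. No Szeg\H{o} condition is assumed, and the results cover all $L^p$ norms, $1\le p\le\infty$. For orthogonal polynomials on sets with finitely many components, we show that all limits of the ratios lie on a torus determined by the set.
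\end{abstract}

\maketitle

\section{Introduction}

Fix a compact set $K\subset\C$ with logarithmic capacity $C(K)>0$ and equilibrium measure $\mu_K$, and a finite Borel measure $d\mu=f\,d\mu_K+d\mu_s$ on $K$, where $\mu_s\perp\mu_K$. For $1\le p<\infty$ let $P_n=P_n(\cdot\,;\mu)$ be a monic polynomial of degree $n$ with the least $L^p(\mu)$ norm. For $p=2$ these are the orthogonal polynomials. The Widom factors are
\begin{equation}
W_n^p(\mu)=\frac{\|P_n\|_p}{C(K)^n}.
\end{equation}
Alpan and Zinchenko \cite{AZ20}, extending the case $p=2$ of \cite{Alp19}, proved the sharp bound
\begin{equation}\label{LB}
W_n^p(\mu)\ge S(f)^{1/p},\qquad S(f)=\exp\Big[\int\log f\,d\mu_K\Big].
\end{equation}
Under the Szeg\H{o} condition $S(f)>0$ there is a detailed asymptotic theory. It was developed by Widom \cite{Wid69} for systems of smooth curves and arcs; see \cite{AZ26,BERW26,BEZ25} for recent advances.

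When $S(f)=0$ the bound \eqref{LB} says nothing, and on the unit circle the Widom factors tend to zero. The basic result in this regime is Rakhmanov's theorem \cite{Rak77,Rak83}. Let $p=2$ and let $K$ be a circle or an interval. Then the single assumption
\begin{equation}\label{E}
f>0\quad\mu_K\text{-a.e.}
\end{equation}
implies
\begin{equation}\label{R1}
\frac{W^p_{n+1}(\mu)}{W^p_n(\mu)}\to1,\qquad \frac{P_{n+1}(z)}{P_n(z)}\to C(K)\Phi(z),
\end{equation}
where $\Phi$ maps the exterior of $K$ conformally onto the exterior of the unit disc. M\'at\'e, Nevai and Totik \cite{MNT87a,MNT87b} built on it a relative version of Szeg\H{o}'s theory. In particular, for $g$ bounded above and away from zero,
\begin{equation}\label{R2}
\frac{W_n^p(g\mu)}{W_n^p(\mu)}\to S(g)^{1/p},\qquad \frac{|P_n|^p\,d\mu}{\|P_n\|_p^p}\to d\mu_K\ \text{ weakly}.
\end{equation}

Rakhmanov's theorem has been extended to a circular arc \cite{BL98}, to measures with mass points off the interval \cite{Den04}, to periodic spectra \cite{DKS10}, and, in terms of right limits, to general subsets of the line \cite{Rem11} and of the circle \cite{BRZ09}. All of this concerns $p=2$ and relies on the recurrence relations available on a line or a circle. For measures in the plane, Saff \cite{Saf10} and Simanek \cite{Sim12,Sim14} related ratio asymptotics to the measures $|P_n|^2d\mu$ and to the Hessenberg matrix of multiplication by $z$. We know of no earlier proof that \eqref{E} implies \eqref{R1} on a general analytic Jordan curve, or on an interval when $p\ne2$.

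Our aim is to prove that \emph{\eqref{E} implies \eqref{R1} and \eqref{R2} for all $1\le p<\infty$ on every continuum whose outer boundary is Ahlfors regular}. This class contains all piecewise $C^1$ Jordan curves, arcs and trees, with corners and cusps allowed, and all Lipschitz and chord-arc domains. The measure may have an arbitrary singular part and may charge the interior. We prove the corresponding result for weighted Chebyshev polynomials, $p=\infty$. For several components \eqref{R1} generally fails, and for $p=2$ we identify a torus containing all limits of the ratios. This is a planar form of the finite gap theorems of \cite{DKS10,Rem11}.

No recurrence relation is used. All the results come from one inequality for the product of a polynomial of degree about $n$ and the Cauchy transform of a measure annihilating the polynomials of degree below $n$. Near a typical boundary point, on the scale $1/n$, the frequencies of the polynomial lie in an interval, and only the two endpoint frequencies can interact with the measure. A translation then aligns the phases of these two contributions. The use of such products is classical, cf.\ \cite{Saf10}. The idea of obtaining limits of exponential type at most points by means of maximal functions comes from Lubinsky's work on universality \cite{Lub12}.

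The paper is arranged as follows. Section 2 fixes the setting and collects estimates for Cauchy transforms. Section 3 proves the main inequality. In Section 4 we deduce \eqref{R1} and \eqref{R2}, and in Section 5 we treat $p=\infty$. Section 6 deals with several components, and Section 7 lists open problems.

\section{Cauchy transforms on Ahlfors regular sets}

In this section we state our standing assumptions and recall the tools we need. Let $\ell$ denote length (one-dimensional Hausdorff measure). From now on $K$ is a union of finitely many disjoint continua, none of them a point, $\Omega=\overline\C\setminus K$ is connected, and $\Gamma=\partial K$ is Ahlfors regular:
\[
\ell(\Gamma\cap B(z,r))\le Ar,\qquad z\in\C,\ r>0.
\]
Connectedness of $\Omega$ is no restriction, since filling in holes changes neither $C(K)$ nor $\mu_K$. The letter $A$ denotes constants that may change from line to line. We write $G_E(z)=\int\log|z-y|\,d\mu_E(y)-\log C(E)$ for the Green function of a compact set $E$, and $G=G_K$. We use \cite{Ran95} for potential theory.

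Let $\psi:\D\to\Omega$ be a conformal map fixing $\infty$, where $\D$ is the exterior of finitely many disjoint closed discs. For $\xi\in\partial\D$ let $\xi^t\in\D$ be the point at distance $t$ from $\xi$ along the normal. Let $N$ denote the nontangential maximal function, taken in a fixed collar of $\partial\D$. Near each circle $\psi$ is a Riemann map composed with a map that is conformal across the circle, so the classical boundary theory \cite{Pom92} applies. Thus $\psi$ is continuous up to $\partial\D$, $N\psi'\in L^1$, the measures $\mu_K$ and $\ell|_\Gamma$ are mutually absolutely continuous, and
\begin{equation}\label{area}
\int_{\partial\D}v\,|d\xi|=\int_\Gamma\sum_{\xi\in\psi^{-1}(x)}\frac{v(\xi)}{|\psi'(\xi)|}\,d\ell(x).
\end{equation}
By Zinsmeister's theorem \cite{Zin85}, Ahlfors regularity gives $\log|\psi'|\in BMO$. So a small negative power of $|\psi'|$ is integrable, and by H\"older's inequality there is $\gamma>0$ with
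\begin{equation}\label{power}
|\psi^{-1}(E)|\le A\,\ell(E)^\gamma,\qquad E\subset\Gamma.
\end{equation}
For $F$ analytic in $\Omega\setminus\{\infty\}$ put $F^\psi=(F\circ\psi)\psi'$. We write $F\in E^1$ if $F^\psi$ is of Hardy class $H^1$ near $\partial\D$. Integrals $\oint$ over the boundary of $\Omega$ are computed on $\partial\D$, so an arc is traversed twice.

The following hold at $\ell$-a.e.\ $x\in\Gamma$; see \cite[Chs.~6, 10]{Pom92}, \cite[Ch.~16]{Mat95} and \cite[\S2.2]{Fal85}. We call such points \emph{typical}.
\begin{enumerate}
\item[(i)] There is a unit vector $\tau$ with $\dist(y,x+\tau\R)=o(|y-x|)$ as $y\to x$ in $\Gamma$.
\item[(ii)] The point $x$ has one or two preimages $\xi$. At each of them $\psi'$ has a nonzero nontangential limit and $\psi(\xi^t)=x\pm i\tau|\psi'(\xi)|t+o(t)$, with opposite signs if there are two. We call the sides $\pm$ that occur \emph{exterior}. On a side that is not exterior, the normal starts in $K$. Hence
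\[
G(x\pm ir\tau)=a_\pm r+o(r),\qquad r\downarrow0,
\]
where $a_\pm>0$ on an exterior side and $a_\pm=0$ otherwise.
\item[(iii)] For a finite measure $\lambda$ given in advance, the blow-ups $\lambda^{(n)}(B)=n\lambda(x+\tau B/n)$ converge vaguely to $\lambda'(x)\,du$. Here $du$ is Lebesgue measure on $\R$, and $\lambda'$ is the density of the absolutely continuous part of $\lambda$ with respect to $\ell|_\Gamma$.
\item[(iv)] $\limsup\ell(\Gamma\cap U)/\operatorname{diam}U\le1$ as discs $U\ni x$ shrink to $x$.
\end{enumerate}

For a complex measure $\lambda$ on $\C$ with total variation $\|\lambda\|$ put
\[
\Cau\lambda(z)=\int\frac{d\lambda(y)}{z-y},\qquad
T\lambda(x)=\sup_{r>0}\bigg(\Big|\int_{|y-x|>r}\frac{d\lambda(y)}{x-y}\Big|+\frac{|\lambda|(\overline B(x,r))}{r}\bigg).
\]
By David's theorem \cite{Dav84} and Calder\'on--Zygmund theory \cite[Chs.~2, 3]{Tol14},
\begin{equation}\label{weak}
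\ell\{x\in\Gamma:T\lambda(x)>M\}\le A\|\lambda\|/M.
\end{equation}
Let $r=|z-x|>0$. Splitting the integrals at $|y-x|=2r$ gives
\begin{align}
\Big|\int_{|y-z|\ge r/2}\frac{d\lambda(y)}{z-y}\Big|&\le A\,T\lambda(x),\label{est1}\\
\int\log\Big|\frac{z-y}{x-y}\Big|\,d\lambda(y)&\le Ar\,T\lambda(x).\label{est2}
\end{align}
In \eqref{est2} we assume either that $\lambda\ge0$, or that $\lambda$ is real and $\dist(z,\operatorname{supp}\lambda)\ge r/2$.

\begin{lemma}\label{hardy}
There are $s_0>0$ and $A$, depending only on $K$, with the following property. If $n\ge0$ and a complex measure $\lambda$ on $K$ annihilates the polynomials of degree less than $n$, then
\[
\big\|N\big((e^{nG}|\Cau\lambda|)\circ\psi\big)\big\|_{L^{s_0}(\partial\D)}\le A\|\lambda\|.
\]
\end{lemma}

\begin{proof}
Take $s_0=\gamma/2$. Let $z\in\Omega\setminus\{\infty\}$ and let $\omega_z$ be harmonic measure at $z$. By \eqref{est1}, $|\Cau\lambda(z)|\le A\,T\lambda(x)$ for all $x\in\Gamma$ with $|x-z|\le2\dist(z,K)$. By Beurling's estimate these $x$ form a set of $\omega_z$-measure at least $1/A$. Hence
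\[
|\Cau\lambda(z)|^{s_0/2}\le H(z):=A\int(T\lambda)^{s_0/2}\,d\omega_z.
\]
By \eqref{power} and \eqref{weak}, $H\circ\psi$ is the Poisson integral of a function of $L^2$ norm at most $A\|\lambda\|^{s_0/2}$.

Since $\Cau\lambda(z)=O(z^{-n-1})$ at infinity, $v=(e^{nG}|\Cau\lambda|)^{s_0/2}$ is subharmonic in $\Omega$. The maximum principle in $\{G>\varepsilon\}$ gives $v\le e^{n\varepsilon s_0/2}H$ there, so $v\le H$ in $\Omega$. Now apply the Hardy--Littlewood maximal theorem.
\end{proof}

\section{An asymptotic H\"older inequality}

In this section we prove the inequality on which the rest of the paper depends. In the notation below, and with $g=1$, H\"older's inequality bounds the modulus of $\frac1{2\pi i}\oint F_n\,dz=\int\varphi_n\,d\sigma_n$ by $1$. The theorem says that in the limit the modulus can be moved inside the contour integral.

\begin{theorem}\label{key}
Let $1\le p<\infty$, $1/p+1/p'=1$ and $k\in\Z$. Let $\mu$ satisfy \eqref{E}, and let $g$ be a Borel function on $K$, bounded above and away from zero. For $n$ in an infinite subset of $\mathbb N$, let $\varphi_n$ be a polynomial of degree at most $n+k$, and let $\sigma_n=h_n\mu$ annihilate the polynomials of degree less than $n$. Assume that
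\[
\|g\varphi_n\|_{L^p(\mu)}\le1,\qquad\|h_n\|_{L^{p'}(\mu)}\le1.
\]
Then the functions $F_n=\varphi_n\,\Cau\sigma_n$ are locally bounded in $\Omega\setminus\{\infty\}$. Every locally uniform limit point $F$ belongs to $E^1$ and satisfies
\begin{equation}\label{main}
\frac1{2\pi}\oint g|F|\,|dz|\le1.
\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1: a reduction.} Put $q_n=\Cau\sigma_n$. Then
\[
F_n=\Cau(\varphi_n\sigma_n)+L_n,\qquad L_n(z)=\int\frac{\varphi_n(z)-\varphi_n(y)}{z-y}\,d\sigma_n(y).
\]
Here $L_n$ is a polynomial of degree less than $k$, and is zero if $k\le0$. The norms $\|\sigma_n\|$ and $\|\varphi_n\sigma_n\|$ are bounded.

It suffices to treat the case of bounded $L_n$. Indeed, suppose that the largest modulus $c_n$ of the coefficients of $L_n$ tends to infinity along a subsequence, and that $L_n/c_n\to L\ne0$. For any $b>0$ the bounded case applies to $b\varphi_n/c_n$ and gives $b\oint g|L|\,|dz|\le2\pi$, which is absurd.

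So let $L_n$ be bounded and $F_n\to F$. By Lemma \ref{hardy} and $N\psi'\in L^1$, there is $s\in(0,1)$ such that
\begin{equation}\label{Hs}
\|NF_n^\psi\|_{L^{2s}}+\big\|N\big((e^{nG}|q_n|)\circ\psi\big)\big\|_{L^{2s}}\le A.
\end{equation}

\emph{Step 2: the good sets.} Let $w=\mu'$, so that $w>0$ $\ell$-a.e.\ on $\Gamma$. Put
\[
\alpha_n=|g\varphi_n|^p\mu,\qquad\beta_n=|h_n|^{p'}\mu,\qquad\nu_n=\alpha_n/p+\beta_n/p',
\]
with $\beta_n=0$ if $p=1$. Then $\|\nu_n\|\le1$.

Fix $\delta>0$. Constants $A_\delta$ may depend on $\delta$, but not on $n$, on the point $x$, or on the parameter $R$ below. Choose a set $X\subset\Gamma$ of points typical for $\mu$ and $g^p\mu$, with $\ell(\Gamma\setminus X)<\delta$. We require that $T\mu_K$ be bounded on $X$, and that $w$, $a_++a_-$ and the values $|\psi'(\xi)|$ at the preimages be bounded above and away from zero there. By (iv) we may also require, for some $r_0>0$, that
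\begin{equation}\label{dens}
\ell(X\cap B(y,r))\le2(1+\delta)r,\qquad y\in\C,\ r\le r_0.
\end{equation}

Since $\int|\varphi_n|^pw\,d\ell$ is bounded and $w>0$ a.e., we have $\ell\{x\in\Gamma:|\varphi_n(x)|>M\}\to0$ as $M\to\infty$, uniformly in $n$. For a non-polar compact set $E\subset\Gamma$, monotonicity of harmonic measure gives $\mu_E\ge\mu_K|_E$, and hence $\|\mu_E-\mu_K\|\le2\mu_K(\Gamma\setminus E)$. Also $G_E=0$ $\ell$-a.e.\ on $E$. By \eqref{weak} we can therefore choose numbers $M_j$, independent of $n$, such that the sets $E_{n,j}=\{x\in\Gamma:|\varphi_n(x)|\le M_j\}$ satisfy
\begin{equation}\label{good1}
G_{E_{n,j}}(x)=0,\qquad T(\mu_{E_{n,j}}-\mu_K)(x)\le1/j\qquad\text{for all }j\ge1,
\end{equation}
outside a set of length at most $\delta$. By \eqref{weak}, \eqref{Hs} and the absolute continuity of $\psi$ on $\partial\D$, there is $M$ such that, outside another set of length at most $\delta$,
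\begin{equation}\label{good2}
\begin{gathered}
T\sigma_n(x)+T\alpha_n(x)+T\beta_n(x)\le M,\\
NF_n^\psi(\xi)+N\big((e^{nG}|q_n|)\circ\psi\big)(\xi)\le M\quad\text{for }\xi\in\psi^{-1}(x).
\end{gathered}
\end{equation}
Let $X_n$ be the set of $x\in X$ satisfying \eqref{good1} and \eqref{good2}. Then $\ell(\Gamma\setminus X_n)\le3\delta$.

For $R>0$ and $\xi\in\psi^{-1}(X)$ put $\rho(\xi)=\lceil R/|\psi'(\xi)|\rceil$ and $\xi_n=\xi^{\rho(\xi)/n}$. Let
\[
\kappa_R(z)=\frac1\pi\frac R{|z|^2+R^2},\qquad\Pi_n(x)=\int\kappa_{R/n}(y-x)\,d\nu_n(y).
\]
In the next two steps we show that, for $R\ge A_\delta$ and every $x$ lying in infinitely many $X_n$,
\begin{equation}\label{local}
\limsup_{n\to\infty,\ x\in X_n}\bigg[g(x)\sum_{\xi\in\psi^{-1}(x)}\frac{|F_n^\psi(\xi_n)|}{|\psi'(\xi)|}-2\pi\Pi_n(x)\bigg]\le\frac{A_\delta}R.
\end{equation}

\emph{Step 3: local limits.} After a rigid motion, $x=0$ and $\tau=1$. We work along a subsequence realizing the upper limit in \eqref{local}, and pass to further subsequences freely.

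The Bernstein--Walsh inequality gives $|\varphi_n|\le M_j\exp[(n+|k|)G_{E_{n,j}}]$. Apply \eqref{est2} to $\mu_{E_{n,j}}$ and to $\mu_{E_{n,j}}-\mu_K$, using \eqref{good1} and (i). We get
\[
G_{E_{n,j}}(z)\le A_\delta|z|\quad(z\in\C),\qquad G_{E_{n,j}}(\pm ir)\le G(\pm ir)+Ar/j,
\]
the latter for $r$ below a threshold depending only on $x$. Hence $\varphi_n(z/n)\to P(z)$ locally uniformly, where $P$ is entire of exponential type. Since $j$ is arbitrary,
\[
\limsup_{r\to\infty}r^{-1}\log|P(\pm ir)|\le a_\pm.
\]
By (iii), $\alpha_n^{(n)}$ converges vaguely to $d\alpha=g(0)^pw(0)|P(u)|^p\,du$. So \eqref{good2} gives $\int_{-r}^r|P|\,du\le A_\delta r$ for all $r$. The Poisson inequality for $\log|P|$ \cite[\S6.5]{Boa54} and Jensen's inequality now yield, for $\pm\Im z>0$,
\begin{equation}\label{Pbound}
|P(z)|e^{-a_\pm|\Im z|}\le\int\kappa_{|\Im z|}(u-\Re z)|P(u)|\,du\le A_\delta\frac{|z|}{|\Im z|}.
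\end{equation}

By \eqref{good2} we may assume that $\beta_n^{(n)}\to\beta$ and $\sigma_n^{(n)}\to\sigma$ vaguely. Since $\mu^{(n)}\to w(0)\,du$, H\"older's inequality shows that $|\sigma_n^{(n)}|\to0$ on compact subsets of $\C\setminus\R$. Thus $\sigma$ lives on $\R$. For real $t$, Young's inequality gives
\[
g(0)|P(\cdot+t)|\,|\sigma_n^{(n)}|\le\tfrac1p\,g(0)^p|P(\cdot+t)|^p\mu^{(n)}+\tfrac1{p'}\beta_n^{(n)},
\]
and in the limit
\begin{equation}\label{young}
g(0)|P(u+t)|\,d|\sigma|(u)\le\tfrac1p\,d\alpha(u+t)+\tfrac1{p'}\,d\beta(u).
\end{equation}
In particular both $\sigma$ and $P(\cdot+t)\sigma$ have variation $O(r)$ on $[-r,r]$ as $r\to\infty$. For any measure $\lambda$ on $\R$ with this property put
\[
\Cau_0\lambda(z)=\int\Big(\frac1{z-u}-\frac1{i-u}\Big)d\lambda(u).
\]
Then $\Cau_0\lambda(z)=O\big((1+|z|)^2(1+|\Im z|^{-1})\big)$, and $\Cau_0\lambda(\pm ir)=O(\log r)$ as $r\to\infty$.

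For $z\notin\R$ let
\[
Q_n(z)=\int_{|y-z|\ge|\Im z|/2}\frac{d\sigma_n^{(n)}(y)}{z-y}.
\]
By \eqref{est1}, $|Q_n(\pm ir)|\le A_\delta$, so we may assume that $Q_n(i)$ converges. The kernel of $Q_n(z)-Q_n(i)$ is bounded, is $O(|y|^{-2})$, and is continuous near $\R$. Therefore $Q_n\to Q=Q(i)+\Cau_0\sigma$ locally uniformly off $\R$. On compact subsets of an exterior side, $Q_n(z)=q_n(z/n)$ for large $n$. Evaluating the bound on $e^{nG}|q_n|$ in \eqref{good2} at $\psi(\xi^{r/(n|\psi'(\xi)|)})$, we find
\begin{equation}\label{Qbound}
|Q(\pm ir)|\le A_\delta e^{-a_\pm r},\qquad r>0.
\end{equation}
On a side that is not exterior this also holds, since there $a_\pm=0$.

\emph{Step 4: aligning the phases.} Fix $t\in\R$ and consider
\[
Z(z)=P(z+t)Q(z)-\Cau_0\big(P(\cdot+t)\sigma\big)(z).
\]
The singularities on $\R$ cancel, so $Z$ is entire. The bounds of Step 3 give
\[
Z(z)=O\big((1+|z|)^3(1+|\Im z|^{-2})e^{(a_++a_-)|\Im z|}\big).
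\]
Averaging $\log|Z|$ over unit discs removes the factor $1+|\Im z|^{-2}$. So $Z$ is of exponential type and grows at most polynomially on $\R$. By \eqref{Pbound} and \eqref{Qbound}, $Z(\pm ir)=O(\log r)$. The Phragm\'en--Lindel\"of theorem in the four quadrants shows that $Z$ is a polynomial, and hence a constant. The identity $Z(iR)=Z(-iR)$ reads
\begin{equation}\label{ident}
P(t+iR)Q(iR)-P(t-iR)Q(-iR)=-2\pi i\int\kappa_R(u)P(u+t)\,d\sigma(u).
\end{equation}

Let $0\le t\le2\pi/(a_++a_-)\le R$. By \eqref{Pbound} and Cauchy's estimate, the derivative of $P(z)e^{\pm ia_\pm z}$ is at most $A_\delta/R$ on the segment from $\pm iR$ to $t\pm iR$. With \eqref{Qbound} this gives
\[
\big|P(t\pm iR)Q(\pm iR)-e^{\mp ia_\pm t}(PQ)(\pm iR)\big|\le A_\delta/R.
\]
Since $a_++a_->0$, we can choose $t$ in the stated range so that
\[
\big|e^{-ia_+t}(PQ)(iR)-e^{ia_-t}(PQ)(-iR)\big|=|(PQ)(iR)|+|(PQ)(-iR)|.
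\]
Now insert \eqref{young} in \eqref{ident}. We have $\kappa_R(u-t)\le(1+At/R)\kappa_R(u)$ and $\int\kappa_R\,d\alpha\le A_\delta$. Therefore
\begin{equation}\label{twosides}
\begin{split}
g(0)\sum_\pm|(PQ)(\pm iR)|&\le2\pi\int\kappa_R\,d\Big(\frac\alpha p+\frac\beta{p'}\Big)+\frac{A_\delta}R\\
&\le2\pi\liminf\Pi_n(0)+\frac{A_\delta}R,
\end{split}
\end{equation}
because $\Pi_n(0)=\int\kappa_R\,d\nu_n^{(n)}$.

Finally, let $\xi$ be the preimage belonging to an exterior side $\pm$, and put $t_n=R/(n|\psi'(\xi)|)$. By (ii), $F_n^\psi(\xi^{t_n})/\psi'(\xi)\to(PQ)(\pm iR)$. By \eqref{good2} and Cauchy's estimate, $|F_n^\psi(\xi_n)-F_n^\psi(\xi^{t_n})|\le A_\delta/R$. Thus \eqref{twosides} implies \eqref{local}.

\emph{Step 5: integration.} By \eqref{dens}, $\int_X\kappa_{R/n}(y-x)\,d\ell(x)\le1+\delta+o(1)$ uniformly in $y$. Hence $\int_X\Pi_n\,d\ell\le1+\delta+o(1)$. The bracket in \eqref{local} is at most $A_\delta$ on $X_n$, so we may integrate it using Fatou's lemma and \eqref{area}. Fixing $R$ large enough, we obtain
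\begin{equation}\label{integr}
\limsup_{n\to\infty}\int_{\psi^{-1}(X_n)}(g\circ\psi)|F_n^\psi(\xi_n)|\,|d\xi|\le2\pi+8\delta.
\end{equation}

Put $\rho=1$ off $\psi^{-1}(X)$. Then $\rho$ takes finitely many values $m$. By \eqref{Hs} we may assume that, for each of them, $|F_n^\psi(\xi^{m/n})|^s$ converges weakly in $L^2(\partial\D)$ to some $V_m$. The subharmonic function $|F_n^\psi|^s$ is dominated by its Poisson integral in the annuli $\{\xi^t:m/n<t<t_0\}$, where $t_0$ is small and fixed. Letting $n\to\infty$ and then taking boundary limits gives $|F^\psi|^s\le V_m$ a.e. Consequently $|F_n^\psi(\xi_n)|^s$ converges weakly to a function $V\ge|F^\psi|^s$.

Let $V^\delta$ be a weak limit point of the same functions multiplied by the indicator of $\psi^{-1}(X_n)$. By \eqref{power}, \eqref{Hs} and the Cauchy--Schwarz inequality, $\|V-V^\delta\|_{L^1}\le A\delta^{\gamma/2}$, with $A$ independent of $\delta$. By \eqref{integr} and convexity,
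\[
\int_{\partial\D}(g\circ\psi)(V^\delta)^{1/s}\,|d\xi|\le2\pi+8\delta.
\]
As $\delta\to0$, $\min(V^\delta,|F^\psi|^s)\to|F^\psi|^s$ in measure, and Fatou's lemma gives \eqref{main}. Since $NF^\psi\in L^{2s}$ and the boundary values of $F^\psi$ are integrable, Smirnov's theorem gives $F\in E^1$.
\end{proof}

\section{Ratio asymptotics on connected sets}

In this section $K$ is connected and $\D=\{|\zeta|>1\}$. We normalize $\Phi=\psi^{-1}$ by $\Phi(z)\sim z/C(K)$ at infinity. For $g$ bounded above and away from zero, let $D_g$ be the zero-free analytic function on $\Omega$ with
\[
\log|D_g(z)|=\int\log g\,d\omega_z,\qquad D_g(\infty)=S(g).
\]
When $p=1$ the extremal polynomials need not be unique, and any choice is allowed.

\begin{theorem}\label{rak}
Let $K$ be a continuum as in Section 2, let $1\le p<\infty$, and let $\mu$ satisfy \eqref{E}. Let $g$ be a Borel function on $K$, bounded above and away from zero, and let $k\in\Z$. Then
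\begin{align}
\lim_{n\to\infty}\frac{W^p_{n+k}(g\mu)}{W^p_n(\mu)}&=S(g)^{1/p},\label{ratW}\\
\lim_{n\to\infty}\frac{P_{n+k}(z;g\mu)}{P_n(z;\mu)}&=\big(C(K)\Phi(z)\big)^k\Big(\frac{S(g)}{D_g(z)}\Big)^{1/p},\label{ratP}
\end{align}
locally uniformly in $\Omega\setminus\{\infty\}$. In particular, \eqref{R1} holds.
\end{theorem}

\begin{proof}
Let $t_n$ and $\tilde t_n$ be the minimal norms for $\mu$ and $g\mu$. By the Hahn--Banach theorem there is $h_n$ with $\|h_n\|_{L^{p'}(\mu)}=1$ such that $\sigma_n=h_n\mu$ annihilates the polynomials of degree less than $n$ and $\int y^n\,d\sigma_n=t_n$. Then $\Cau\sigma_n(z)\sim t_nz^{-n-1}$ at infinity. The function
\[
U_n=D_g^{1/p}\,\frac{\Phi^{1-k}}{\Phi'}\,\frac{P_{n+k}(\cdot\,;g\mu)}{\tilde t_{n+k}}\,\Cau\sigma_n
\]
is analytic in $\Omega$, including infinity, where
\[
U_n(\infty)=S(g)^{1/p}\frac{W_n^p(\mu)}{W^p_{n+k}(g\mu)}.
\]
Apply Theorem \ref{key} with $g^{1/p}$ in place of $g$. It shows that the $U_n$ form a normal family, and that for every limit point $U$ the function $U\circ\psi$ lies in the unit ball of $H^1(\D)$. Hence $\limsup U_n(\infty)\le1$.

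The measure $g\mu$ also satisfies \eqref{E}. Replacing $(\mu,g,k,n)$ by $(g\mu,1/g,-k,n+k)$ gives $\limsup1/U_n(\infty)\le1$. This proves \eqref{ratW}.

Every limit point now has $U(\infty)=1\ge\|U\circ\psi\|_{H^1}$. So $U\circ\psi$ is nonnegative on the circle, and therefore $U\equiv1$. Thus $U_n\to1$ locally uniformly. Dividing by the same relation for $g=1$, $k=0$ cancels $\Cau\sigma_n$, and \eqref{ratP} follows from \eqref{ratW}.
\end{proof}

The next result contains the second half of \eqref{R2}. It also extends the convergence of the recurrence coefficients on an interval to the Hessenberg matrix of a planar measure.

\begin{theorem}\label{weakthm}
Under the assumptions of Theorem \ref{rak} put $\varphi_n=P_n/\|P_n\|_p$. Then for every bounded Borel function $v$ on $K$,
\begin{equation}\label{wk}
\lim_{n\to\infty}\int v|\varphi_n|^p\,d\mu=\int v\,d\mu_K.
\end{equation}
If $p=2$ and $\psi(\zeta)=\sum_{k\ge-1}\psi_k\zeta^{-k}$, then
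\begin{equation}\label{hess}
\lim_{n\to\infty}\int z\,\varphi_{n+k}\overline{\varphi_n}\,d\mu=\psi_k,\qquad k\ge-1.
\end{equation}
Conversely, if $\mu$ has infinite support and \eqref{wk} holds for all such $v$, then $\mu$ satisfies \eqref{E}.
\end{theorem}

\begin{proof}
We may take $v$ real. Using $P_n$ as a trial polynomial for $e^{\varepsilon v}\mu$, we get from \eqref{ratW} that
\[
\int e^{\varepsilon v}|\varphi_n|^p\,d\mu\ge\bigg[\frac{W_n^p(e^{\varepsilon v}\mu)}{W_n^p(\mu)}\bigg]^p\to\exp\Big[\varepsilon\int v\,d\mu_K\Big].
\]
Expanding to first order as $\varepsilon\to0^\pm$ gives \eqref{wk}.

For $p=2$ we may take $h_n=\overline{\varphi_n}$ in the previous proof, and then $\varphi_{n+k}\,\Cau(\overline{\varphi_n}\mu)\to\Phi^{k-1}\Phi'$. Multiplying by $z/(2\pi i)$ and integrating over a large circle gives \eqref{hess}.

If \eqref{E} fails, there is a Borel set with $\mu$-measure zero and positive $\mu_K$-measure. Its indicator violates \eqref{wk}.
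\end{proof}

\section{Ratio asymptotics for weighted Chebyshev polynomials}

In this section we treat $p=\infty$, again for connected $K$. Let $w\ge0$ be upper semicontinuous on $\Gamma$. Let $T_{n,w}$ be the monic polynomial of degree $n$ minimizing $\sup_\Gamma w|T_{n,w}|$, and let $W_n^\infty(w)$ be this minimum divided by $C(K)^n$. The choice $w=1$ gives the Chebyshev polynomials of $K$.

\begin{theorem}
Suppose that $w>0$ $\mu_K$-a.e. Let $g$ be positive and continuous on $\Gamma$, and let $k\in\Z$. Then, locally uniformly in $\Omega\setminus\{\infty\}$,
\[
\lim_{n\to\infty}\frac{W^\infty_{n+k}(gw)}{W_n^\infty(w)}=S(g),\qquad
\lim_{n\to\infty}\frac{T_{n+k,gw}(z)}{T_{n,w}(z)}=\big(C(K)\Phi(z)\big)^k\frac{S(g)}{D_g(z)}.
\]
\end{theorem}

\begin{proof}
We first check that Theorem \ref{key} remains true if its norm conditions are replaced by
\[
\sup_\Gamma gw|\varphi_n|\le1,\qquad|\sigma_n|\le w\beta_n,
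\]
where $\beta_n$ is a probability measure on $\Gamma$. Step 1 is unchanged, since $\|\sigma_n\|$ and $\|\varphi_n\sigma_n\|$ are again bounded. In Step 2 put $\alpha_n=0$ and $\nu_n=\beta_n$, and use points typical for $\ell|_\Gamma$ and $w\ell|_\Gamma$. The sets $E_{n,j}$ are available because $|\varphi_n|\le A/w$.

In Step 3, blowing up the inequality $gw|\varphi_n|\,\ell\le\ell$ gives $g(0)w(0)|P|\le1$ on $\R$, which yields \eqref{Pbound}. By (i), the measures $\sigma_n^{(n)}$ vanish on any compact subset of $\C\setminus\R$ for large $n$. Upper semicontinuity gives $|\sigma|\le w(0)\beta$. Hence $g(0)|P(\cdot+t)|\,|\sigma|\le\beta$, which is \eqref{young} with $1/p=0$ and $p'=1$. The norms are not used anywhere else.

It remains to find the dual measures. The set $Y=\{(y,u):y\in\Gamma,\ 0\le u\le w(y)\}$ is compact. By the Hahn--Banach theorem there is a complex measure $\lambda$ on $Y$ with $\|\lambda\|=1$ such that $\int uy^j\,d\lambda=0$ for $j<n$ and $\int uy^n\,d\lambda=\sup_\Gamma w|T_{n,w}|$. Let $\sigma_n$ and $\beta_n$ be the projections of $u\lambda$ and $|\lambda|$ to $\Gamma$. Then $|\sigma_n|\le w\beta_n$, and the proof of Theorem \ref{rak} applies with $g$ in place of $g^{1/p}$.
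\end{proof}

\section{Ratio asymptotics and the isospectral torus}

In this section $K$ has $m\ge1$ components and $p=2$. We write $\varphi_n$ for the orthonormal polynomials. The limits will be described by Widom's extremal functions \cite{Wid69}.

Multivalued functions on $\Omega$ are regarded as functions on the universal cover, with a fixed base point over $\infty$. The characters $\chi$ of the fundamental group of $\Omega$ form a torus of dimension $m-1$. Let $\Phi$ be the multivalued analytic function with $|\Phi|=e^G$ and $\Phi(z)\sim z/C(K)$, and let $\chi_\Phi$ be its character. Let $H^2(\chi)$ be the space of analytic functions $v$ with character $\chi$ for which $|v|^2$ has a harmonic majorant. The square of the norm is the value of the least majorant at $\infty$. Let $e_\chi$ be the normalized reproducing kernel of $H^2(\chi)$ at $\infty$, with $e_\chi(\infty)>0$.

\begin{theorem}\label{torus}
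Let $K$ be as in Section 2 and let $\mu$ satisfy \eqref{E}. Then every sequence of degrees tending to infinity has a subsequence, and there is a character $\chi$, such that along this subsequence, for all $k\in\Z$,
\begin{equation}\label{tor}
\frac{W^2_{n+k}(\mu)}{W^2_n(\mu)}\to\frac{e_\chi(\infty)}{e_{\chi\chi_\Phi^{-k}}(\infty)},\qquad
\frac{\varphi_{n+k}}{\varphi_n}\to\Phi^k\,\frac{e_{\chi\chi_\Phi^{-k}}}{e_\chi}.
\end{equation}
The second limit is locally uniform in $\Omega$ outside a finite set.
\end{theorem}

\begin{proof}
Let $q_n=\Cau(\overline{\varphi_n}\mu)$. By Theorem \ref{key} and a diagonal argument, we may assume that $\varphi_{n+k}q_{n+l}\to F_{kl}\in E^1$ for all $k,l\in\Z$. We regard the differentials $\eta_{kl}=F_{kl}\,dz/(2\pi i)$, and all functions below, as defined on $\D$. Orthonormality and Cauchy's theorem give $\oint\eta_{kl}=\delta_{kl}$.

Let $(c_k)$ be a finitely supported unit vector. Apply Theorem \ref{key}, after a shift of the index, to $\varphi=\sum c_k\varphi_{n+k}$ and $h=\overline\varphi$. For $\eta=\sum c_k\overline{c_l}\,\eta_{kl}$ we obtain
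\[
\oint|\eta|\le1=\oint\eta.
\]
Hence $\eta\ge0$ on $\partial\D$. By the reflection principle for $H^1$ and polarization, all $\eta_{kl}$ continue analytically across $\partial\D$, and $\eta_{lk}=\overline{\eta_{kl}}$ there.

The coefficient of $z^{k-l-1}$ in $F_{kl}$ at infinity is $\lim\|P_{n+l}\|_2/\|P_{n+k}\|_2$. It is positive, since the reciprocal limit is finite too. Put
\[
\phi_k=\eta_{k0}/\eta_{00}=\lim\varphi_{n+k}/\varphi_n,
\]
where the limit is taken off infinity and the finitely many zeros of $\eta_{00}$. Then $\eta_{kl}=\phi_k\eta_{0l}$. On $\partial\D$ we therefore have
\[
\eta_{0k}=\overline{\phi_k}\,\eta_{00},\qquad\eta_{kk}=|\phi_k|^2\eta_{00}.
\]

For finite $\zeta\in\D$ let $d(\zeta)\ge0$ be the largest order of a pole of any $\phi_k$ at $\zeta$. It is at most the order of the zero of $\eta_{00}$ there. Let $\omega$ be harmonic measure on $\partial\D$ at $\infty$; it has a positive analytic density. Let $u$ be the product of the finite Blaschke product with zeros of orders $d(\zeta)$ and the outer function with $|u|^2\omega=\eta_{00}$ on $\partial\D$, normalized by $u(\infty)>0$. Let $\chi$ be its character. The boundary zeros of $\eta_{00}$ have even order, so $u$ continues analytically across $\partial\D$.

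The function $u_k=\phi_ku/\Phi^k$ has no poles in $\D$, has character $\chi\chi_\Phi^{-k}$, and is positive at $\infty$. On $\partial\D$ we have $|u_k|^2\omega=\eta_{kk}$. So $u_k$ has no poles on the boundary either, and $\|u_k\|=1$. For $v\in H^2(\chi\chi_\Phi^{-k})$,
\[
\int v\,\overline{u_k}\,d\omega=\oint v\,\frac{\Phi^k\eta_{0k}}u.
\]
Each $\eta_{jk}=\phi_j\eta_{0k}$ is analytic at finite points, so $\eta_{0k}$ vanishes at $\zeta$ to order at least $d(\zeta)$. Thus $\Phi^k\eta_{0k}/u$ has no finite poles in $\D$. It has a simple pole at $\infty$, and its modulus on $\partial\D$ is $|u_k|\omega$. By the residue theorem the integral is a constant multiple of $v(\infty)$. Hence $u_k=e_{\chi\chi_\Phi^{-k}}$ for every $k$, and in particular $u=e_\chi$. This gives the second limit in \eqref{tor}. The first follows by comparing leading coefficients at infinity.
\end{proof}

For $K\subset\R$ the right-hand sides of \eqref{tor} describe the isospectral torus of Jacobi matrices \cite{SY97}. In general, if $j\mu_K(K')$ is an integer for every component $K'$, then $\chi_\Phi^j=1$, and Theorem \ref{torus} gives $W^2_{n+j}(\mu)/W_n^2(\mu)\to1$.

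\section{Open problems}

\textit{Problem 1.} We used Ahlfors regularity to obtain \eqref{power} and \eqref{weak}. Does \eqref{E} imply \eqref{R1} on every continuum with rectifiable boundary? Does it do so on every continuum?

\textit{Problem 2.} On the real line, the theorems of \cite{Den04,Rem11} allow mass points outside $K$ and sets with infinitely many gaps. Our results allow neither. Which sequences of mass points in $\Omega$ preserve \eqref{R1}? What replaces Theorem \ref{torus} when $K$ is a Cantor set of positive length on a smooth curve?

\textit{Problem 3.} The bound \eqref{LB} also holds for $0<p<1$, where the duality used here is not available. Does Theorem \ref{rak} extend to this range? It also remains to describe the limits in Theorem \ref{torus} for $p\ne2$.

\end{document}
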